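\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\F}{{\mathbb{F}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\cY}{{\mathcal{Y}}}
\newcommand{\Irr}{{\rm Irr}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GaL}{\Gamma{\rm L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{slemma}{Lemma}[subsection]
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[A proof of Gluck's conjecture]{A proof of Gluck's conjecture on the largest character degree of a solvable group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a finite solvable group, $F(G)$ its Fitting subgroup and $b(G)$ the largest degree of its irreducible characters. We prove that $|G:F(G)|\leq b(G)^2$, as Gluck conjectured in 1985. The inequality follows from an orbit theorem for solvable linear groups in which a stabilizer is measured by its projective character degrees as well as by its order.
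\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite solvable group with Fitting subgroup $F(G)$, and let $b(G)$ be the largest degree of a complex irreducible character of $G$. Gluck \cite{Gl2} proved that $|G:F(G)|\leq b(G)^{13/2}$ and conjectured that the exponent can be lowered to $2$. Espuelas \cite{Esp} confirmed this for groups of odd order, Dolfi and Jabara \cite{DJ} for groups with abelian Sylow $2$-subgroups, and Yang \cite{Y3} for groups of order prime to $3$. Cossey, Halasi, Mar\'oti and Nguyen \cite{CHMN} treated the case where $|G:F(G)|$ is not divisible by $6$. For arbitrary solvable groups, Moret\'o and Wolf \cite{MoW} obtained the exponent $3$. The best exponent known to us, about $2.595$, is due to Yang \cite{Y4}.

The usual approach is through the action of $H=G/F(G)$ on the character group $V$ of $F(G)/\Phi(G)$. A regular orbit on $V\oplus V$ gives an orbit of size at least $|H|^{1/2}$ on $V$, and hence a character of the required degree. Such regular orbits exist in coprime actions, see Dolfi \cite{Dol}, and in characteristic at least $5$, see Halasi and Mar\'oti \cite{HM}. In general, however, all orbits may be too short. The group $\GL_2(2)\wr S_3$ has order $36^2$, while its orbits on $\F_2^6$ have sizes $1,9,27,27$. So the characters of the stabilizer have to be used too. We do this by means of the following invariant.

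\begin{definition}\label{def:sigma}
For a finite group $I$ and a cocycle $\alpha\in Z^2(I,\C^\times)$, let $b_\alpha(I)$ be the largest dimension of a simple module for the twisted group algebra $\C^\alpha I$. For a finite group $Q$, we set
\[\sigma(Q):=\max\left\{\frac{|I|}{b_\alpha(I)}:\ I\leq Q,\ \alpha\in Z^2(I,\C^\times)\right\}.\]
\end{definition}

Like the order, $\sigma$ is monotone on subgroups and submultiplicative in extensions. Unlike the order, it registers how far a group is from being abelian. Writing $H_v$ for the stabilizer of a vector $v$, we can state our results.

\begin{theorem}\label{thm:orbit}
Let $H$ be a finite solvable group and $V$ a finite faithful completely reducible $H$-module, possibly of mixed characteristic. Then there is $v\in V$ such that
\[\sigma(H_v)\leq |H|^{1/2}.\]
\end{theorem}

\begin{theorem}\label{thm:gluck}
Every finite solvable group $G$ satisfies
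\[|G:F(G)|\leq b(G)^2.\]
\end{theorem}

As in \cite{Esp,Dol}, we work with two vectors at a time. Instead of asking that their stabilizers meet trivially, we ask that the vectors lie in different orbits and that the product of the two values of $\sigma$ be at most the order of the group. When imposed on all subnormal subgroups, this condition survives every imprimitive extension. The primitive groups are then handled with the structure theory in \cite{MW} and Yang's theorem on regular orbits \cite{Y1,Y2}. Class numbers, which are also submultiplicative \cite{Gal}, were used for related bounds in \cite{GR,CHMN}.

Section \ref{sec:sigma} contains the properties of $\sigma$ and the results that we quote. In Section \ref{sec:balanced}, we introduce the inductive condition and carry out the imprimitive step. In Section \ref{sec:primitive}, we deal with the primitive groups and prove both theorems.

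\section{Some properties of $\sigma$}\label{sec:sigma}

All groups are finite. We write $k(Q)$ for the number of conjugacy classes of $Q$, and $\circ$ for a central product. A vector is \emph{regular} for a group if its stabilizer is trivial. Vector spaces are taken over the prime field $\F_p$, and primitive linear groups are irreducible by definition. Put
\[\beta(Q):=\frac{|Q|}{\sigma(Q)}\qquad\mbox{and}\qquad \tau(Q):=\frac{\sigma(Q)^2}{|Q|}=\frac{|Q|}{\beta(Q)^2}.\]

\begin{lemma}\label{lem:mult}
The following hold.
\begin{itemize}
\item[(i)] If $Q_1\leq Q$, then $\sigma(Q_1)\leq\sigma(Q)\leq|Q|$.
\item[(ii)] Let $K\unlhd G$, and let $\theta\in\Irr(K)$ have inertia group $J$. Then some $\chi\in\Irr(G)$ over $\theta$ satisfies $\chi(1)\geq\theta(1)|G:K|/\sigma(J/K)$.
\item[(iii)] If $N\unlhd Q$, then $\sigma(Q)\leq\sigma(N)\sigma(Q/N)$. Hence $\beta(Q)\geq\beta(N)\beta(Q/N)$ and $\tau(Q)\leq\tau(N)\tau(Q/N)$.
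\end{itemize}
\end{lemma}

\begin{proof}
(i) This is immediate from the definition.

(ii) By Clifford theory \cite[Chapters 6 and 11]{Is}, there is a cocycle $\alpha$ of $J/K$ such that the largest degree of an irreducible character of $G$ over $\theta$ is $\theta(1)|G:J|\,b_\alpha(J/K)$. Now $b_\alpha(J/K)\geq|J:K|/\sigma(J/K)$.

(iii) Let $I\leq Q$ and let $\alpha$ be a cocycle of $I$. Choose a finite central extension $\tilde I$ of $I$ and a linear character $\lambda$ of its kernel which realize the class of $\alpha$. Let $K$ be the preimage of $I\cap N$ in $\tilde I$. There is $\theta\in\Irr(K)$ over $\lambda$ with $\theta(1)=b_\alpha(I\cap N)\geq|I\cap N|/\sigma(N)$. As $\tilde I/K$ embeds in $Q/N$, parts (i) and (ii) give
\[b_\alpha(I)\geq\frac{\theta(1)\,|I:I\cap N|}{\sigma(Q/N)}\geq\frac{|I|}{\sigma(N)\sigma(Q/N)}.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:values}
The following hold.
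\begin{itemize}
\item[(i)] If $Q$ is nonabelian, then $\beta(Q)\geq2$, so $\tau(Q)\leq|Q|/4$.
\item[(ii)] If every Sylow subgroup of $Q$ is cyclic or quaternion, then $\beta(Q)=b(Q)$.
\item[(iii)] $\tau(Q)\leq k(Q)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A proper subgroup has order at most $|Q|/2$. Each $\C^\alpha Q$ is semisimple and noncommutative, so $b_\alpha(Q)\geq2$.

(ii) Every subgroup $I$ has trivial Schur multiplier, and $b(Q)\leq|Q:I|\,b(I)$.

(iii) The algebra $\C^\alpha I$ has at most $k(I)$ simple modules, and $k(I)\leq|Q:I|\,k(Q)$ by \cite{Gal}. Thus $b_\alpha(I)^2\geq|I|^2/(|Q|\,k(Q))$, and $\sigma(Q)^2\leq|Q|\,k(Q)$.
\end{proof}

For example, we have
\begin{equation}\label{eq:values}
\beta(S_3)=2,\qquad\beta(\SL_2(3))=3,\qquad\beta(\GL_2(3))\geq\beta(Q_8)\beta(S_3)=4.
\end{equation}

We now recall the structure of a primitive solvable linear group from \cite[Corollary 1.10 and Section 2]{MW}. Its notation is kept for the rest of the paper. As usual, $\GaL_1(q)$ is the group of invertible semilinear maps of $\F_q$.

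\begin{theorem}\label{thm:structure}
Let $\Gamma\leq\GL(V)$ be solvable and primitive. Let $F=F(\Gamma)$, a $p'$-group, and let $Z$ be the socle of the cyclic group $Z(F)$. Then $\Gamma$ has normal subgroups $E$, $T$, $U$ with the following properties.
\begin{itemize}
\item[(a)] $F=ET$, $[E,T]=1$ and $E\cap T=Z=Z(E)$.
\item[(b)] $U$ is cyclic, $Z\leq U\leq T$, $|T:U|\leq2$ and $C_T(U)=U$.
\item[(c)] The Sylow subgroups of $E$ are extraspecial or of prime order. The group $E/Z$ is a direct product of chief factors of $\Gamma$, each of which is nondegenerate for the commutator form.
\item[(d)] $C_\Gamma(Z)\cap C_\Gamma(E/Z)=F$.
\item[(e)] $U$ spans a field $\F_q$, over which $\Gamma$ acts semilinearly. The dimension of $V$ over $\F_q$ is divisible by $e:=|E:Z|^{1/2}$. If $e=1$, then $\Gamma\leq\GaL_1(|V|)$.
\end{itemize}
\end{theorem}

In particular, each prime divisor of $e$ divides $q-1$. We need four more known results.

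\begin{theorem}\label{thm:known}
The following hold.
\begin{itemize}
\item[(i)] {\rm(Gluck \cite{Gl1})} In a primitive solvable permutation group of degree greater than $9$, some subset has trivial setwise stabilizer.
\item[(ii)] {\rm(Seress \cite{Ser})} The points of a solvable permutation group can be colored with at most five colors so that only the identity preserves every color.
\item[(iii)] {\rm(Halasi and Mar\'oti \cite{HM})} If $p\geq5$, then every solvable completely reducible subgroup of $\GL(V)$ has a regular vector in $V\oplus V$.
\item[(iv)] {\rm(Yang \cite{Y1,Y2})} If $e\notin\{1,2,3,4,8,9,16\}$ in Theorem \ref{thm:structure}, then $\Gamma$ has a regular vector in $V$.
\end{itemize}
\end{theorem}

Three standard facts are used without further comment. Subnormal subgroups of completely reducible groups are completely reducible. Abelian completely reducible groups have regular vectors. Finally, if $M$ is subnormal and $K$ is normal in a group, then $[K,M,\ldots,M]\leq M$ when $M$ is repeated often enough.

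The next lemma bounds $\tau$ for linear groups of small dimension.

\begin{lemma}\label{lem:small}
Let $L\leq\GL(X)$ be solvable and completely reducible, where $|X|$ is $5$, $7$, or a divisor of $2^8$ or of $3^4$. Then $\tau(L)\leq|X|$. If $|X|\leq16$ and $L$ is nonabelian, then $\tau(L)\leq|X|/2$.
\end{lemma}

\begin{proof}
We induct on $|X|$. If $L$ is abelian, then $\tau(L)\leq|L|\leq|X|$, so let $L$ be nonabelian. If $X=X_1\oplus X_2$ is a proper decomposition, we may assume that $L/C_L(X_1)$ is nonabelian. Both claims then follow from $\tau(L)\leq\tau(L/C_L(X_1))\,\tau(C_L(X_1))$, since $C_L(X_1)$ is faithful on $X_2$. So let $L$ be irreducible.

\smallskip
\emph{Case 1: $L$ is primitive and $e=1$.} Here $L\leq\GaL_1(p^d)$ with $|X|=p^d$. The bound $\tau(L)\leq|L|/4$ proves both claims, unless $L=\GaL_1(2^d)$ with $3\leq d\leq8$. For $d=3,4$, Lemma \ref{lem:values} (ii) gives $\beta(L)=d$, so $\tau(L)=(2^d-1)/d$. For $d=5,6,7,8$, we have $k(L)=11,22,25,48$ respectively, and Lemma \ref{lem:values} (iii) applies.

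\smallskip
\emph{Case 2: $L$ is primitive and $e>1$.} By Theorem \ref{thm:structure} (e), the pair $(|X|,e)$ is $(9,2)$, $(64,3)$, $(81,2)$ or $(81,4)$. In each case $Z=E'$, so $L/F$ is faithful and completely reducible on $E/Z$. For the first pair, $L$ is $\SL_2(3)$ or $\GL_2(3)$, and $\tau(L)\leq3$ by \eqref{eq:values}. For the others we use $\tau(L)\leq\frac14|F|\,\tau(L/F)$ and induction.

For $(64,3)$, we have $|F|=27$ and $\tau(L)\leq\frac{27}4\cdot9<64$. For $(81,2)$, we have $|F|\leq64$ and $\tau(L)\leq16\cdot4$. For $(81,4)$, we have $|F|=32$ and $L/F\leq{\rm Sp}_4(2)\simeq S_6$. If $L/F$ is abelian, then it has odd order, at most $9$; otherwise $\tau(L/F)\leq8$. So $\tau(L)\leq72$.

\smallskip
\emph{Case 3: $L$ is imprimitive.} Write $X$ as a direct sum of $m\geq2$ blocks of size $w$ which are permuted primitively by $P=L/N$, where $N$ is the kernel on the blocks. Irreducibility forces $w\geq3$, so $m\leq4$.

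Let $m=2$, so that $w\leq16$. If $N$ is abelian, then $\tau(L)\leq|N|/2\leq|X|/2$. If not, then $N$ induces a nonabelian group on a block, so $\tau(N)\leq\frac w2\cdot w$ and $\tau(L)\leq|X|$. The second claim remains to be checked only for $L\leq S_3\wr C_2$ with $|L|>32$. Then either $L$ has a normal subgroup $S_3\times S_3$, so that $\beta(L)\geq4$, or $L=C_3^2\rtimes C_4$ and $k(L)=6$. In both cases $\tau(L)\leq8$.

Let $m=3$ or $4$, so that $k(P)\leq3$ or $5$ respectively. If $w=3$, then $\tau(L)\leq2^mk(P)\leq3^m$. If $w=4$, then $N$ has a series with $m$ factors, each of which is $1$, $C_3$ or $S_3$. These groups have $\tau=1$, $3$, $3/2$. Unless $N=C_3^m$, we get $\tau(L)\leq\frac123^mk(P)\leq4^m$. If $N=C_3^m$, then the preimage $N_1$ of the socle of $P$ is nonabelian of order $3^mm$, and $\tau(L/N_1)\leq m-1$. Hence $\tau(L)\leq\frac143^mm(m-1)\leq4^m$.
\end{proof}

\section{Balanced linear groups}\label{sec:balanced}

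\begin{definition}
Let $\Gamma\leq\GL(V)$.
\begin{itemize}
\item[(i)] $\Gamma$ is \emph{balanced} if there are disjoint $\Gamma$-invariant subsets $\cX,\cY$ of $V$ such that, for each subnormal subgroup $M$ of $\Gamma$, some $x\in\cX$ and $y\in\cY$ satisfy
\[\sigma(M_x)\,\sigma(M_y)\leq|M|.\]
\item[(ii)] $\Gamma$ is \emph{small} if it has at least five regular orbits on $V\oplus V$.
\end{itemize}
\end{definition}

The vectors $x$ and $y$ may depend on $M$, and one of them may be zero. A subgroup of a small group is small. If the stabilizer in $\Gamma$ of some vector has five regular orbits on $V$, then $\Gamma$ is small.

\begin{theorem}\label{thm:imprimitive}
Let $H\leq\GL(V)$ be solvable, and suppose that $H$ permutes the summands of $V=W_1\oplus\dots\oplus W_n$ primitively, where $n\geq2$. Let $\Gamma_i$ be the group induced on $W_i$ by its stabilizer. If $\Gamma_1$ is balanced, then so is $H$.
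\end{theorem}

\begin{proof}
Let $\Omega=\{1,\ldots,n\}$, let $N$ be the kernel of $H$ on $\Omega$, and put $P=H/N$. Translating the two sets for $\Gamma_1$ by elements of $H$, we get well-defined sets $\cX_i,\cY_i\subset W_i$ which show that $\Gamma_i$ is balanced. We say that $\sum v_i$ has \emph{type} $\Delta\subset\Omega$ if $v_i\in\cX_i$ for $i\in\Delta$ and $v_i\in\cY_i$ for $i\notin\Delta$. A vector has at most one type, and $H$ acts on types through $P$.

Let $M$ be subnormal in $H$, and put $S=MN/N$. Let $N_0=M\cap N$ and $N_i=C_{N_0}(W_1\oplus\dots\oplus W_i)$. The group $M_i\simeq N_{i-1}/N_i$ induced by $N_{i-1}$ on $W_i$ is subnormal in $\Gamma_i$, and $|M|=|S|\prod|M_i|$. Choose $x_i\in\cX_i$ and $y_i\in\cY_i$ with $\sigma((M_i)_{x_i})\,\sigma((M_i)_{y_i})\leq|M_i|$. For $\Delta\subset\Omega$, set
\[v(\Delta)=\sum_{i\in\Delta}x_i+\sum_{i\notin\Delta}y_i,\qquad
\pi(\Delta)=\prod_{i\in\Delta}\sigma((M_i)_{x_i})\prod_{i\notin\Delta}\sigma((M_i)_{y_i}).\]
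Intersect $M_{v(\Delta)}$ with the series $M\geq N_0\geq\dots\geq N_n=1$. The top factor embeds in the setwise stabilizer $S_\Delta$, and the others embed in the groups occurring in $\pi(\Delta)$. By Lemma \ref{lem:mult} and the choice of $x_i,y_i$,
\begin{equation}\label{eq:type}
\sigma(M_{v(\Delta)})\leq\sigma(S_\Delta)\,\pi(\Delta)\qquad\mbox{and}\qquad\pi(\Delta)\,\pi(\Omega-\Delta)\leq|N_0|.
\end{equation}

Suppose first that $n=2$ or $n>9$. Let $\cY$ consist of the vectors of type $\emptyset$ or $\Omega$, and $\cX$ of the vectors of any other type. There is $\Delta$ with $P_\Delta=1$; this is clear for $n=2$ and is Theorem \ref{thm:known} (i) otherwise. Replacing $\Delta$ by its complement if necessary, we have $\pi(\Delta)\leq|N_0|^{1/2}$. Likewise $\pi(\Delta')\leq|N_0|^{1/2}$ for some $\Delta'\in\{\emptyset,\Omega\}$. Then $v(\Delta)\in\cX$ and $v(\Delta')\in\cY$, and \eqref{eq:type} gives
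\[\sigma(M_{v(\Delta)})\,\sigma(M_{v(\Delta')})\leq\sigma(S)\,|N_0|\leq|M|.\]

Now suppose that $3\leq n\leq9$. Let $\cX$ and $\cY$ consist of the vectors whose types have sizes $1$ and $n-1$ respectively. The socle $O$ of $P$ is a regular elementary abelian group on which $P/O$ acts faithfully and irreducibly. The subnormal subgroup $L=SO/O$ is completely reducible on $O$. Hence it is faithful on $X=[O,L]$, and $X=[X,L]\leq S$. The point stabilizer $S_1$ embeds in $L$. By Lemma \ref{lem:small},
\[\sigma(S_1)^2\leq|L|\,\tau(L)\leq|L|\,|X|\leq|S|.\]
Taking $\Delta=\{1\}$ in \eqref{eq:type}, we obtain $\sigma(M_{v(\Delta)})\,\sigma(M_{v(\Omega-\Delta)})\leq|S|\,|N_0|=|M|$.
\end{proof}

For most primitive groups, it is enough to look at stabilizers in the Fitting subgroup.

\begin{lemma}\label{lem:criterion}
In Theorem \ref{thm:structure}, let $e\in\{2,3,4,8,9,16\}$, and let $r$ be the prime dividing $e$. Suppose that $x,y\in V$ lie in different $\Gamma$-orbits, that $F_x=1$, that $|E_y|$ divides $r$ and that $|F_y|$ divides $r^2$. Then $\Gamma$ is balanced.
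\end{lemma}

\begin{proof}
We take for $\cX$ and $\cY$ the orbits of $x$ and $y$. Let $M$ be subnormal in $\Gamma$. Put $K=M\cap F$, $B=C_M(E/Z)$ and $L=M/B$, and write $Z=Z_r\times Z_{r'}$.

A Sylow subgroup of $Z$ has prime order, so it lies in $M$ unless $M$ centralizes it. Also $B$ centralizes $Z_r=E'$. By Theorem \ref{thm:structure} (d), the group $B/K$ is therefore faithful on the cyclic group $M\cap Z_{r'}$, and $|B:K|\leq|K|_{r'}$. The group $L$ is faithful and completely reducible on $X=[E/Z,L]$, and $|X|$ divides $e^2$. By Lemma \ref{lem:small},
\begin{equation}\label{eq:top}
\tau(M/K)\leq|B:K|\,\tau(L)\leq|K|_{r'}\,|X|.
\end{equation}

We claim that $|K_y|\,|X|\leq|K|_r$. This is clear if $L=1$, since $K_y$ is an $r$-group. Let $L\neq1$, and let $E_1$ be the preimage of $X$ in $O_r(E)$. As $X=[X,L]$, the group $M\cap E_1$ maps onto $X$. If $M$ does not centralize $Z_r$, then $Z_r\leq M$. If it does, then $L$ preserves the commutator form, so $X$ is nondegenerate and $Z_r=(M\cap E_1)'\leq M$. Thus $K$ contains $E_1$, which has order $r|X|$. If $O_r(K)=E_1$, then $|K_y|\leq|E_y|\leq r$. Otherwise $|K|_r\geq r^2|X|$. The claim follows.

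Since $K_x=1$, Lemma \ref{lem:mult}, \eqref{eq:top} and the claim give
\[\sigma(M_x)\,\sigma(M_y)\leq|K_y|\,\sigma(M/K)^2=|K_y|\,|M:K|\,\tau(M/K)\leq|M|.\qedhere\]
\end{proof}

\section{Primitive groups in characteristics $2$ and $3$}\label{sec:primitive}

Throughout this section, $\Gamma\leq\GL(V)$ is solvable and primitive, and $p\in\{2,3\}$.

\begin{theorem}\label{thm:primitive}
The group $\Gamma$ is balanced or small.
\end{theorem}

If $\Gamma$ has a regular vector, then it is balanced with $\cX=\{0\}$ and $\cY=V-\{0\}$. By Theorem \ref{thm:known} (iv), three cases are left:
\[e=1;\qquad p=2,\ e\in\{3,9\};\qquad p=3,\ e\in\{2,4,8,16\}.\]
In the last two, let $r$ be the prime dividing $e$. Then $F/U$ is an elementary abelian $r$-group. The stabilizer in $F$ of a nonzero vector meets $U$ trivially, so it is an elementary abelian $r$-group as well.

\begin{lemma}\label{lem:fixed}
In these two cases, if $D\leq F$ and $D\cap U=1$, then $|C_V(D)|=|V|^{1/|D|}$.
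\end{lemma}

\begin{proof}
Let $1\neq g\in D$. Then some commutator $[g,f]$ with $f\in F$ generates $Z_r$. Indeed, if $g\notin T$, we can take $f\in E$. If $g\in T-U$, then $r=2$ and the commutators $[g,u]$ with $u\in U$ form a nontrivial $2$-subgroup of $U$. So $g$ is conjugate to $gz$ for all $z\in Z_r$. Let $\varphi$ be the Brauer character of $F$ on $V$. As $C_V(Z_r)=0$, we have $r\varphi(g)=\sum_z\varphi(gz)=0$. Hence $V$ is a free $\F_pD$-module.
\end{proof}

\subsection{Semilinear groups and the space of order $9$}

\begin{slemma}\label{lem:semilinear}
If $e=1$ or $|V|=9$, then $\Gamma$ is balanced or small.
\end{slemma}

\begin{proof}
Let $\Gamma\leq\GaL_1(p^d)$. If $a$ generates the field $\F_{p^d}$, then the pair $(1,a)$ is regular for $\GaL_1(p^d)$. Two such pairs lie in the same orbit only if their second entries have the same minimal polynomial. There are at least five monic irreducible polynomials of degree $d$, and so $\Gamma$ is small, unless $|V|\in\{2,3,4,8,9,16\}$.

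For these six spaces, take $\cX=\{0\}$ and $\cY=V-\{0\}$. Given a subnormal subgroup $M$, we need $y\neq0$ with $\sigma(M_y)\leq\beta(M)$. Recall that $O_p(M)=1$.

Suppose that $|V|\neq9$. Then $\GaL_1(|V|)$ has cyclic Sylow subgroups. The cyclic group $M_0$ of multiplications in $M$ is self-centralizing in $M$. For $|V|=4,16$ this follows from $O_2(M)=1$; for $|V|=8$ it holds since $|M|$ is $1$, $7$ or $21$; and for $|V|\leq3$ it is trivial. Hence $\beta(M)=b(M)=|M:M_0|\geq|M_y|$ for each $y\neq0$.

Suppose that $|V|=9$. If $3$ divides $|M|$, then $M$ is $\SL_2(3)$ or $\GL_2(3)$, and $M_y$ is $C_3$ or $S_3$. So $\sigma(M_y)=3\leq\beta(M)$ by \eqref{eq:values}. If $M$ is a nonabelian $2$-group, then $|M_y|\leq2\leq\beta(M)$. If $M$ is abelian, we choose $y$ regular for $M$.
\end{proof}

\subsection{Characteristic $2$}

\begin{slemma}
If $p=2$ and $e\in\{3,9\}$, then $\Gamma$ is balanced.
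\end{slemma}

\begin{proof}
Here $F$ has odd order, $U=Z(F)$ and $|V|\geq4^e$. A coset of $U$ contains at most three elements of order $3$. So $F$ has at most $3(e^2-1)/2$ noncentral subgroups of order $3$. This number is $12$ or $120$, and it is less than $|V|^{2/3}$. By Lemma \ref{lem:fixed}, there is $x$ with $F_x=1$.

Fix a noncentral $g\in F$ of order $3$. Consider the subgroups of order $9$ which contain $g$ and meet $U$ trivially. Their images in $F/U$ are isotropic planes containing $gU$, and each plane comes from at most three of them. So there are none if $e=3$, and at most $12<|V|^{2/9}$ if $e=9$. By Lemma \ref{lem:fixed}, their fixed spaces do not cover $C_V(g)$. Thus $F_y=\langle g\rangle$ for some $y$, and Lemma \ref{lem:criterion} applies.
\end{proof}

\subsection{Characteristic $3$}

In this subsection, $p=3$, $e\in\{2,4,8,16\}$ and $|V|>9$. Put $R=O_2(F)$ and $s=|V|^{1/2}\geq9$. We call an involution \emph{noncentral} if it differs from $-1$. We shall use repeatedly that $t$ subspaces of size $t$ cannot cover a space of size $t^2>1$.

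The extraspecial group $2^{1+2n}_\pm$ has $4^n\pm2^n-2$ noncentral involutions. Its elementary abelian subgroups which avoid the center have order at most $2^n$ for the plus type, and at most $2^{n-1}$ for the minus type. The centralizer of a noncentral involution $g$ is $\langle g\rangle\times2_\pm^{1+2(n-1)}$. The group has a unique faithful irreducible module over $\F_3$, of dimension $2^n$.

\begin{slemma}\label{lem:extraspecial}
On these modules, the following hold.
\begin{itemize}
\item[(i)] $2^{1+4}_+$ has a regular vector.
\item[(ii)] In $2^{1+4}_-$, each nonzero vector has a stabilizer of order $2$.
\item[(iii)] For $2^{1+6}_-$, exactly $1440$ nonzero vectors are not regular.
\end{itemize}
\end{slemma}

\begin{proof}
(i) The group is $Q_8\circ Q_8$, acting on the $2\times2$ matrices over $\F_3$ by left and right multiplication. An element of order $4$ in $Q_8$ has no eigenvector, so the matrices of rank one are regular.

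(ii) Stabilizers of nonzero vectors have order at most $2$. So the ten noncentral involutions fix disjoint sets of $8$ nonzero vectors, and these account for all $80$.

(iii) Each of the $54$ noncentral involutions $g$ fixes $80$ nonzero vectors. By (ii), applied to the fixed space of $g$, each such vector has a stabilizer of order $4$. So the number is $54\cdot80/3$.
\end{proof}

\begin{slemma}\label{lem:Q8}
If $R\simeq Q_8$, then $\Gamma$ is small.
\end{slemma}

\begin{proof}
No nontrivial element of $F$ fixes a nonzero vector. So the stabilizer $S$ in $\Gamma$ of a nonzero vector embeds in $\Gamma/F$. Write $q=3^a$. By Theorem \ref{thm:structure} (d) and (e), $|S|\leq6a$. We have $a\neq2$, since $4$ does not divide $|U|$, and $s\geq\max\{9,3^a\}$. Therefore $|S|\leq2s/3$.

Let $1\neq g\in S$. There is $f\in F$ with $[g,f]\neq1$. Then $C_V(g)\cap C_V(g^f)=0$, so $|C_V(g)|\leq s$. Hence $S$ has at least $s^2-(|S|-1)s\geq5|S|$ regular vectors.
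\end{proof}

\begin{slemma}\label{lem:81}
If $|V|=81$, then $\Gamma$ is balanced or small.
\end{slemma}

\begin{proof}
Suppose that $e=2$. Then $q\leq9$, and $E\simeq Q_8$ by Theorem \ref{thm:structure} (c). By Lemma \ref{lem:Q8}, we may assume that $|U|$ is $4$ or $8$. Identify $V$ with the $2\times2$ matrices, with $E$ acting on the left. The normalizer of $E$ is $\GL_2(3)\circ\GL_2(3)$, and $U$ lies in the second factor. Hence $\Gamma\leq\GL_2(3)\circ\GaL_1(9)$. In this group, the stabilizer of the identity matrix is $\GaL_1(9)/\{\pm1\}\simeq D_8$, acting by conjugation. Each of its five involutions fixes $8$ nonzero matrices. So it has at least $40$ regular vectors, and $\Gamma$ is small.

Now let $e=4$, so that $F=E$ is extraspecial. Suppose that $E$ has minus type. An irreducible plane in $E/Z$ has minus type, and an orthogonal sum of two such planes has plus type. So $\Gamma/E$ is an irreducible solvable subgroup of ${\rm O}_4^-(2)\simeq S_5$. A subgroup of order $3$ has nonzero fixed points on $E/Z$, so it is not normal in $\Gamma/E$. Hence $C_5\leq\Gamma/E\leq C_5\rtimes C_4$. Let $S$ be the stabilizer of a nonzero vector. By Lemma \ref{lem:extraspecial} (ii), $|S\cap E|=2$. The group $SE/E$ fixes a nontrivial element of $E/Z$, so it is cyclic of order dividing $4$. Thus $|S|$ divides $8$, and $S$ has at most five involutions.

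None of these involutions $g$ fixes a hyperplane. This is clear if $g\in E$. Otherwise $gE$ inverts $C_5$, so $[E/Z,g]$ is a plane. If $g$ fixed a hyperplane, then each $[f,g]$ with $f\in E$ would fix a nonzero vector and have order at most $2$. The plane would then be totally singular, which is impossible for the minus type. So $S$ has at least $80-5\cdot8=40$ regular vectors, and $\Gamma$ is small.

Finally, let $E=Q_8\circ Q_8$ have plus type, acting on matrices as before. Then $\Gamma/E\leq{\rm O}_4^+(2)\simeq S_3\wr C_2$. Let $x$ have rank one and let $y$ be the identity matrix, so that $E_x=1$ and $|E_y|=4$. For a subnormal subgroup $M$, put $K=M\cap E$, $L=M/K$ and $X=[E/Z,L]$. As in Lemma \ref{lem:criterion}, $K$ contains the preimage of $X$ if $L\neq1$, and
\[\sigma(M_x)\,\sigma(M_y)\leq|K_y|\,|L|\,\tau(L).\]
The right side is at most $|M|$ if $L=1$. If $|X|=4$, then $K$ contains a copy of $Q_8$, so $|K_y|\leq|K|/8$, while $\tau(L)\leq4$. If $|X|=16$, then $K=E$, and it suffices that $\tau(L)\leq8$. By Lemma \ref{lem:small}, this holds unless $L\simeq C_3^2$. In that case $M=\SL_2(3)\circ\SL_2(3)$ has order $288$, while $|M_x|\leq9$ and $|M_y|=12$. So $\Gamma$ is balanced.
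\end{proof}

\begin{slemma}\label{lem:large}
If $|V|>81$ and $R\not\simeq Q_8$, then $\Gamma$ is balanced.
\end{slemma}

\begin{proof}
We look for vectors $x,y$ as in Lemma \ref{lem:criterion}. By Lemma \ref{lem:fixed}, $F$ has a regular vector if it has at most $s$ noncentral involutions. Similarly, let $g\in EU$ be a noncentral involution, and let $\nu$ be the number of four-groups in $EU$ which contain $g$ and avoid $-1$. If $\nu\leq|V|^{1/4}$, then $(EU)_y=\langle g\rangle$ for some $y$. Such a $y$ has $|E_y|\leq2$ and $|F_y|\in\{2,4\}$, so it is not conjugate to a regular vector of $F$.

\smallskip
\emph{Case 1: $4$ does not divide $|U|$.} Then $T=U$, and $R=O_2(E)$ is extraspecial with $e\geq4$. For $e=4,8,16$, the number of noncentral involutions is at most $18,70,270$, while $s$ is at least $81,81,3^8$. So $x$ exists. Next, $\nu$ is at most $4,18,70$ respectively. So $\nu\leq|V|^{1/4}$, unless $e=8$ and $|V|=3^8$. In that case $F=E$. If $E$ has plus type, then Lemma \ref{lem:extraspecial} (i), applied to $C_V(g)$, gives $y$ with $F_y=\langle g\rangle$.

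Let $E\simeq2_-^{1+6}$ and $|V|=3^8$. By Lemma \ref{lem:extraspecial} (iii), $F$ has $6560-1440=5\cdot2^{10}$ regular vectors. We show that $5$ does not divide $|\Gamma|$. Then the regular vectors form at least two $\Gamma$-orbits, and $x,y$ can both be chosen regular for $F$.

An element of order $5$ would act nontrivially on a chief factor of dimension $4$ or $6$ in $E/Z$. A factor of dimension $4$ would then have minus type, as would the irreducible plane orthogonal to it. This contradicts the type of $E$. Dimension $6$ is also impossible. Indeed, by the cases in Lemma \ref{lem:small}, an irreducible solvable subgroup of $\GL_6(2)$ either has order dividing $27\cdot48$ or lies in $\GaL_1(64)$, $\GL_2(2)\wr S_3$ or $\GL_3(2)\wr C_2$.

\smallskip
\emph{Case 2: $4$ divides $|U|$.} Then $q$ is a power of $9$, and $EU$ contains a noncentral involution $g$. There are $e^2/4-1$ isotropic planes in $EU/U$ containing $gU$. Hence $\nu\leq2(e^2/4-1)\leq9^{e/4}\leq|V|^{1/4}$, and $y$ exists.

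The group $EU$ has $2(e^2-1)$ noncentral involutions. An involution $h\in F-EU$ acts on $U$ as $u\mapsto u^{3^j}$ for some $j$. If $hu$ is an involution, then $u$ is a $2$-element with $u^{3^j+1}=1$. As $8$ does not divide $3^j+1$, the coset $hU$ contains at most four involutions. So $F$ has at most $6e^2-2$ noncentral involutions. These counts give a regular vector, except when $e=4$, $|V|=3^8$ and $T\neq U$.

In this last case, $|U|$ is $4$ or $8$. If $|U|=4$, then $F$ is extraspecial of order $2^7$ and has at most $70\leq s$ noncentral involutions. If $|U|=8$, then $T$ is semidihedral of order $16$. Each involution of $F$ then lies in $E\circ D_8$ or in $E\circ Q_8$. These two groups are extraspecial of opposite types, and their intersection $E\circ C_4$ has $30$ noncentral involutions. So only $70-30=40$ involutions lie outside the group of minus type. By Lemma \ref{lem:extraspecial} (iii), at most $1440+40\cdot80<6560$ nonzero vectors are not regular for $F$.
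\end{proof}

This completes the proof of Theorem \ref{thm:primitive}.

\subsection{The orbit theorem and Gluck's conjecture}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
We induct on $|V|$. Suppose that $V=V_1\oplus V_2$ is a proper decomposition, and put $N=C_H(V_1)$. Choose $v_1\in V_1$ for $H/N$ and $v_2\in V_2$ for $N$ by induction. By Lemma \ref{lem:mult},
\[\sigma(H_{v_1+v_2})\leq\sigma((H/N)_{v_1})\,\sigma(N_{v_2})\leq|H|^{1/2}.\]

So let $V$ be irreducible, of characteristic $p$. It is enough to find $x,y\in V$ with $\sigma(H_x)\sigma(H_y)\leq|H|$. Any regular vector $(x,y)$ in $V\oplus V$ will do, because $H_x\cap H_y=1$ implies $|H_x||H_y|\leq|H|$. By Theorem \ref{thm:known} (iii), we may assume that $p\leq3$.

The module $V$ is induced from a primitive module $W$ of some subgroup $J$. Let $\Gamma$ be the image of $J$ in $\GL(W)$. By Theorem \ref{thm:primitive}, $\Gamma$ is small or balanced.

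Suppose that $\Gamma$ is small. Transport five of its regular orbits on $W\oplus W$ to each translate of $W\oplus W$. Color the translates as in Theorem \ref{thm:known} (ii). In each translate, choose a vector from the orbit indexed by its color. An element of $H$ fixing the sum of these vectors preserves the colors. So it stabilizes each translate, and then acts trivially on it. Hence the sum is a regular vector in $V\oplus V$.

Suppose that $\Gamma$ is balanced. Take a chain $J=J_0<J_1<\dots<J_t=H$ in which each term is maximal in the next. By Theorem \ref{thm:imprimitive} and induction on $i$, the linear group defined by $J_i$ on ${\rm Ind}_J^{J_i}W$ is balanced. So $H$ is balanced, and the case $M=H$ of the definition gives $x$ and $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gluck}]
Let $H=G/F(G)$. By Gasch\"utz's theorem \cite[Theorem 1.12]{MW}, $F(G)/\Phi(G)$ is a faithful completely reducible $H$-module. So is its dual $V=\Irr(F(G)/\Phi(G))$. By Theorem \ref{thm:orbit}, some $\lambda\in V$ has $\sigma(H_\lambda)\leq|H|^{1/2}$. Regard $\lambda$ as a linear character of $F(G)$. By Lemma \ref{lem:mult} (ii), there is $\chi\in\Irr(G)$ over $\lambda$ with
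\[\chi(1)\geq\frac{|H|}{\sigma(H_\lambda)}\geq|G:F(G)|^{1/2}.\qedhere\]
\end{proof}

\end{document}
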